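\documentclass[a4paper,12pt]{article}
\usepackage{amssymb,amsmath,amsthm}
\numberwithin{equation}{section}
\newtheorem{Th}{Theorem}[section]
\newtheorem{Le}{Lemma}[section]
\newtheorem{Rem}{Remark}[section]
\newtheorem{Hyp}{Conjecture}[section]
\newcommand{\A}{\mathcal{A}}
\newcommand{\D}{\mathfrak{D}}
\newcommand{\V}{\mathcal{V}}
\newcommand{\C}{\mathcal{C}}
\newcommand{\Sg}{\mathfrak{S}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\ep}{\epsilon}
\newcommand{\cn}[1]{\langle #1\rangle}
\renewcommand{\le}{\leqslant}\renewcommand{\ge}{\geqslant}
\renewcommand{\partname}{Chapter}

\begin{document}
\title{The Bourgain--Kontorovich theorem in short intervals}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The theorems of Bourgain and Kontorovich on Zaremba's conjecture, and their reinforcements, count denominators in the whole segment $[1,N]$. We prove a local version. If the Hausdorff dimension attached to the alphabet exceeds $3-\sqrt5=0.7639\ldots$, then almost all admissible integers in every interval $[N,N+N^{\kappa}]$ are denominators, with an explicit $\kappa<1$. For partial quotients at most $4$, $5$ and $7$ one can take $\kappa=0.914$, $0.74$ and $0.655$ respectively.

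Bibliography: 18 titles.
\end{abstract}

\part{Introduction}
\section{Historical background}
Fix a finite alphabet $\A\subset\mathbb N$ with $|\A|\ge2$. Let $\D_\A$ consist of the denominators of the fractions $[d_1,\ldots,d_k]$ with all $d_j\in\A$, and put $\D_\A(N)=\D_\A\cap[1,N]$. Let $\delta=\delta_\A$ be the Hausdorff dimension of the set $\mathfrak C_\A$ of infinite continued fractions over $\A$. An integer is \emph{admissible} if it is congruent to an element of $\D_\A$ modulo every $q$.

\begin{Hyp}[Zaremba \cite{Zar}]
The alphabet $\A=\{1,\ldots,5\}$ satisfies $\D_\A=\mathbb N$.
\end{Hyp}

Bourgain and Kontorovich \cite{BK} showed that for $\delta>307/312$ the set $\D_\A$ contains almost all admissible integers. Frolenkov and Kan obtained the following statement for smaller alphabets.

\begin{Th}[{\cite[Theorem 2.1]{FK1}}]\label{old}
If $\delta>1-\frac{27-\sqrt{633}}{16}=0.8849\ldots$, then $\#\D_\A(N)\gg N$.
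\end{Th}

They then lowered the threshold to $5/6$ \cite{FK2}, and Huang \cite{Hu} proved the density one statement in that range. Kan reached $4/5$ in \cite{K1}, $(\sqrt{17}-1)/4$ in \cite{K2} and $(\sqrt{40}-4)/3=0.7748\ldots$ in \cite{K3}. Recent preprints of Shkredov \cite{Sh} and Zhang \cite{Zh} announce that $\D_\A=\mathbb N$ when $\A=\{1,\ldots,A\}$ and $A$ is very large. They do not apply to small alphabets.

A density theorem allows $\D_\A$ to miss whole intervals of length $o(N)$ near $N$. The counting theorem of Magee, Oh and Winter \cite{MOW} reduces the number of exceptions in \cite{BK} to $O(N^{1-c})$ with an unspecified $c>0$, and so gives information on intervals somewhat longer than $N^{1-c}$. We have not found an explicit exponent for short intervals in the literature.

\section{Statement of the main result}
Put
\[
\kappa_0(\delta)=\begin{cases}
\dfrac{1+\delta-\delta^2}{\delta+\delta^2},&\delta\ge\frac56,\\[3mm]
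\max\left\{\dfrac{4-3\delta}{1+\delta},\ \dfrac{3-2\delta^2}{(2\delta-1)(5-2\delta)}\right\},&3-\sqrt5<\delta<\frac56.
\end{cases}
\]
In both ranges $1/2<\kappa_0(\delta)<1$.

\begin{Th}\label{main}
Let $\delta>3-\sqrt5$ and $\kappa_0(\delta)<\kappa<1$. As $N\to\infty$, uniformly for $N^\kappa\le L\le N$, all but $o(L)$ of the admissible integers in $[N,N+L]$ belong to $\D_\A$. In particular, for all large $N$,
\[
\#\bigl(\D_\A\cap[N,N+L]\bigr)\gg L.
\]
\end{Th}

This follows from an asymptotic formula. Let $R(n)$ be the number of words over $\A$ with continuant $n$. The constant $C_\A>0$ and the singular series $\Sg(n)$ are defined in \S\ref{fixed}.

\begin{Th}\label{var}
Under the hypotheses of Theorem \ref{main},
\[
\sum_{N\le n\le N+L}\left|\frac{R(n)}{C_\A n^{2\delta-1}}-\Sg(n)\right|^2=o(L).
\]
\end{Th}

\begin{Rem}\rm
If $\A$ contains two consecutive integers, every integer is admissible (Lemma \ref{sing}). For $\A=\{1,\ldots,A\}$ with $A=4,5,7$ one has $\delta=0.7889\ldots$, $0.8368\ldots$, $0.8889\ldots$ \cite{Je}, which gives the exponents in the abstract. Every alphabet covered by Theorem \ref{old} allows $\kappa=2/3$. The range of $\delta$ in Theorem \ref{main} contains that of \cite{K3}.
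\end{Rem}

\begin{Rem}\rm
One expects Theorem \ref{main} to hold for all $\delta>1/2$ and all $\kappa>0$. We do not prove this. The alphabets $\{1,2\}$ and $\{1,2,3\}$ are not covered, and $\kappa_0(\delta)\to1/2$ as $\delta\to1$. For $\delta\ge5/6$ the exponent is the point at which the diagonal term in \S\ref{rest} balances the mean term of Lemma \ref{sieve}.
\end{Rem}

\begin{Rem}\rm
We use the bilinear method of \cite{BK} in the form developed in \cite{FK1,K1}: a word is cut in two, one part is replaced by an arbitrary lattice point, and Poisson summation leads to a counting problem. The case $\mathbf r=0$ of \S\ref{arcs} comes from these papers. Lemma \ref{pairs} adapts the projection arguments of Kaufman \cite{Ka} and Falconer \cite{Fa}. Lemma \ref{renewal} is a standard renewal argument, cf.\ \cite{La}. The main additional tool is Lemma \ref{sieve}, a large sieve inequality that tolerates unevenly distributed weights on the moduli.
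\end{Rem}

\section{Notation}
We write $\gamma=1-\delta$, so that $\gamma^2+4\gamma<1$. The number $\ep_1>0$ is small in terms of $\delta$ and $\kappa$, and $\ep>0$ is small in terms of $\ep_1$. Implied constants may depend on $\A,\kappa,\ep_1,\ep$. The relation $F\lessapprox G$ means $F\ll N^{C\ep}G$ with an absolute $C$. As usual $e(x)=\exp(2\pi ix)$, and $\|y\|$ is the distance from $y$ to $\Z$ or to $\Z^2$ in the maximum norm. For $c\in\ell^1(\Z)$ we put $\hat c(\theta)=\sum_nc(n)e(-n\theta)$. A star on a sum restricts it to reduced residues.

\part{Preparation for estimating exponential sums}
\section{Continuants and matrices}
For a word $D=(d_1,\ldots,d_k)$ over $\A$, possibly empty, let $\cn D$ be its continuant, $[D]$ its continued fraction, and $x(D)=[d_k,\ldots,d_1]$. Put
\[
M_a=\begin{pmatrix}0&1\\1&a\end{pmatrix},\qquad M(D)=M_{d_1}\cdots M_{d_k}.
\]
The second row and the second column of $M(D)$ are the primitive vectors
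\[
v(D)=\cn D\,(x(D),1),\qquad u(D)=\cn D\,([D],1)^t.
\]
Each of them determines $D$ up to two possibilities. For a concatenation we have
\[
v(D,E)=v(D)M(E),\qquad \cn{D,E}=v(D)u(E)\asymp\cn D\cn E,
\]
\[
|x(D,E)-x(E)|\le\cn E^{-2},\qquad |[D,E]-[D]|\le\cn D^{-2}.
\]
We use Hensley's estimate \cite{He1}, stated for general alphabets in \cite[Theorem 6.1]{FK1}:
\begin{equation}\label{hen}
\#\{D:\cn D\le X\}\asymp X^{2\delta}\qquad(X\ge1).
\end{equation}
It also holds for words of even length alone.

Let $\mathcal S(X)$ be the set of words with continuant at least $X$ all of whose proper suffixes have continuant less than $X$. These words have continuant $\asymp X$, and every $D$ with $\cn D\ge X$ has exactly one suffix in $\mathcal S(X)$.

\begin{Le}\label{window}
Let $J$ be an interval, $d\ge1$, and let $y\in\Z^2$ be primitive modulo $d$. Then
\[
\#\{D:\cn D\le X,\ x(D)\in J,\ d\mid\det(v(D),y)\}\ll1+(|J|X^2/d)^\delta .
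\]
For $d=1$ the same holds with $[D]$ in place of $x(D)$.
\end{Le}
\begin{proof}
First let $J=[0,1]$. Any two of the rows counted have determinant divisible by $d$. Hence only $O(1)$ words have $\cn D<\sqrt d/2$. Write each other word as $(D_1,D_2)$, where $D_1$ is the shortest prefix with $\cn{D_1}\ge\sqrt d/2$. By \eqref{hen} there are $O((X^2/d)^\delta)$ choices of $D_2$. Given $D_2$, the possible rows $v(D_1)$ have length $\asymp\sqrt d$, and their determinants with one fixed such row are multiples of $d$ of size $O(d)$. So there are $O(1)$ of them.

Now let $0<|J|<1$. Only $O(1)$ fractions with denominator $O(|J|^{-1/2})$ lie within $O(|J|)$ of $J$. Thus there are $O(1)$ words with $\cn D<|J|^{-1/2}$, and $O(1)$ possible suffixes in $\mathcal S(|J|^{-1/2})$ for the other words. Remove the suffix and apply the first case. The last assertion follows by reversing words.
\end{proof}

\section{Pairs of words}\label{sp}
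Let $\V$ be the set of words with $\cn D\asymp V$, with fixed implied constants. For $D,D'\in\V$ write
\[
D=(E,H),\qquad D'=(E',H),
\]
where $H$ is the longest common suffix. The pair is \emph{degenerate} if $E$ or $E'$ has at most two letters. There are $O(V^{2\delta})$ degenerate pairs.

Any other pair is said to be \emph{of type} $T$, where $T$ is the power of two with $T\le\cn H^2<2T$. The last letters of $E$ and $E'$ differ and the digits are bounded, so $|x(E)-x(E')|\gg1$. With $B=V/\sqrt T$ we get
\begin{equation}\label{type}
\cn E\asymp\cn{E'}\asymp B,\qquad|\det(v(D),v(D'))|\asymp B^2,\qquad|x(D)-x(D')|\asymp T^{-1}.
\end{equation}
A pair is \emph{$S$-close} if $|\cn D-\cn{D'}|\ll V/S$, again with a fixed implied constant.

\begin{Le}\label{pairs}
Let $1\le S\ll T$ and $d\ge1$. Consider the $S$-close pairs of type $T$ with $d\mid\det(v(D),v(D'))$.

{\rm(a)} Their number is $\ll V^{4\delta}(TSd)^{-\delta}$.

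{\rm(b)} For any $\lambda$, the number of them with $v(D')\equiv\lambda v(D)\pmod d$ is $\ll(T/S)^\delta V^4(Td)^{-2}$.

{\rm(c)} For $1\le Y\le S$ their number is $\ll S^{-\delta}\bigl(V^{4\delta}Y^{-\gamma}(Td)^{-\delta}+YV^{2\delta}\bigr)$.
\end{Le}
\begin{proof}
We may assume $d\ll B^2$. The congruences depend only on $E,E'$. Put $z=v(E)-v(E')$, so that $|z|\asymp B$. Closeness means that
\begin{equation}\label{strip}
|z_1[H]+z_2|\ll B/S.
\end{equation}
For given $E,E'$ this confines $[H]$ to an interval of length $O(1/S)$. By Lemma \ref{window} there are $O((T/S)^\delta)$ choices of $H$. It remains to count the pairs $E,E'$.

(a) By Lemma \ref{window} there are $O(B^{2\delta}(B^2/d)^\delta)$ pairs.

(b) For $i=1,2$ the point $(v(E)_i,v(E')_i)$ lies in the lattice $\{(y,y'):y'\equiv\lambda y\ (\mathrm{mod}\ d)\}$. If there is a solution at all, this lattice has two independent vectors of length $O(B)$, and hence $O(B^2/d)$ points of length $O(B)$. So there are $O((B^2/d)^2)$ pairs.

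(c) Let $\Xi$ be the set of fractions $[H_1]$ with $\cn{H_1}\ll\sqrt Y$. Each $[H]$ is within $O(1/Y)$ of some $\xi\in\Xi$, and then $|z_1\xi+z_2|\ll B/Y$ by \eqref{strip}. Divide all words $E$ with $\cn E\asymp B$ into classes according to the image of $v(E)$ in $\mathbb P^1(\Z/d\Z)$, and put
\[
\Psi(y)=\sum_{\text{classes }\mathcal E}\Bigl|\sum_{E\in\mathcal E}e(y\cdot v(E)/B)\Bigr|^2,\qquad y\in\R^2.
\]
Majorizing by a Fej\'er kernel, we find that the number of pairs is
\begin{equation}\label{fejer}
\ll\frac1Y\sum_{\xi\in\Xi}\int_{|t|\le Y}\Psi(t\xi,t)\,dt.
\end{equation}
The function $\Psi$ is nonnegative and has bounded frequencies, so
\[
\Psi(y)\ll\int\Psi(y')(1+|y-y'|)^{-10}dy'.
\]
Split the integral in \eqref{fejer} into the dyadic ranges $|t|\asymp K$, with $|t|\le1$ for $K=1$. By Lemma \ref{window}, a unit disc meets $O((Y/K)^\delta)$ of the segments $\{(t\xi,t):|t|\asymp K\}$. Thus this range contributes
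\[
\ll Y^{-1}(Y/K)^\delta\int\Psi(y)(1+|y|/K)^{-3}dy.
\]
Majorize $(1+|y|)^{-3}$ by an integrable function whose Fourier transform is supported in the unit disc. The last integral is then $O(K^2)$ times the number of pairs $E,E'$ in one class with $|v(E)-v(E')|\le B/K$. Such a pair is $K$-close, and it is either degenerate or of type $\gg K$. By (a), applied with $B$ in place of $V$, the number of these pairs is $\ll B^{2\delta}+B^{4\delta}(K^2d)^{-\delta}$. Since $\delta>2/3$, summing over $K$ bounds \eqref{fejer} by
\[
Y^{-\gamma}\bigl(Y^{1+\gamma}B^{2\delta}+B^{4\delta}d^{-\delta}\bigr).
\]
Multiplication by $(T/S)^\delta$ completes the proof.
\end{proof}

\section{Continuants in a fixed residue class}\label{fixed}
Let $\Gamma_m\subset GL_2(\Z/m\Z)$ be the group generated by the matrices $M_a$, $a\in\A$. Being finite, it is also generated by them as a semigroup. Put
\[
\Sg_m(n)=\frac m{|\Gamma_m|}\#\{g\in\Gamma_m:g_{22}\equiv n\ (\mathrm{mod}\ m)\}.
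\]
Fix two letters $a<b$, put $k=b-a$, and define
\[
\Sg(n)=\Sg_{k^2}(n)\prod_{p\nmid kn}\frac{p^2}{p^2-1}\prod_{p\nmid k,\ p\mid n}\frac p{p+1}.
\]

\begin{Le}\label{sing}
If $k^2\mid m$, then $\Sg_m(n)$ is given by the formula for $\Sg(n)$ with both products restricted to $p\mid m$. The admissible integers form a nonempty union of classes modulo $k^2$, and $\varphi(n)/n\ll\Sg(n)\ll1$ for admissible $n$.
\end{Le}
\begin{proof}
The matrices $M_a^{-1}M_b$ and $M_bM_a^{-1}$ are the upper and lower unipotent matrices with off-diagonal entry $k$. By the Chinese remainder theorem, $\Gamma_m$ contains the unipotent matrices with entry divisible by $k$ at each prime power $p^j\,\|\,m$ separately. For $p\nmid k$ they generate $SL_2(\Z/p^j\Z)$. So the second row modulo $p^j$ is a uniform primitive vector, independent of the other components. This gives the Euler factors.

For $p\mid k$ and $y=1+k^2x$ we have
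\[
\begin{pmatrix}1&0\\-kx/y&1\end{pmatrix}\begin{pmatrix}1&k\\0&1\end{pmatrix}\begin{pmatrix}1&0\\kx&1\end{pmatrix}\begin{pmatrix}1&-k/y\\0&1\end{pmatrix}=\begin{pmatrix}y&0\\0&1/y\end{pmatrix}.
\]
Multiply $g$ on the right by these diagonal matrices if $p\nmid g_{22}$, and by the upper unipotent ones if $p\mid g_{22}$. This shows that the distribution of $g_{22}$ is invariant under translations by multiples of $k^2$ at $p$, and the formula follows. Consequently $n$ is admissible exactly when $\Sg_{k^2}(n)>0$, which gives the other assertions.
\end{proof}

\begin{Le}\label{renewal}
There is $C_\A>0$ such that, for fixed $m$ and $n$,
\[
\#\{D:\cn D\le X,\ \cn D\equiv n\ (\mathrm{mod}\ m)\}=\Bigl(\frac{\Sg_m(n)}m+o(1)\Bigr)\frac{C_\A}{2\delta}X^{2\delta}.
\]
\end{Le}
\begin{proof}
Consider functions $F(z,g)$, $g\in\Gamma_m$, holomorphic in the disc $|z-1|<3/2$ and continuous on its closure. Put
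\[
\mathcal L_\omega F(z,g)=\sum_{a\in\A}(a+z)^{-2\omega}F\Bigl(\frac1{a+z},gM_a\Bigr).
\]
These operators are compact and depend holomorphically on $\omega$. For $F$ independent of $z$ and $\Re\omega$ large,
\[
\sum_D\cn D^{-2\omega}F(M(D))=(1-\mathcal L_\omega)^{-1}F(0,1).
\]
The functions constant in $g$ and the functions with mean zero in $g$ form invariant subspaces. On the first we use two classical facts \cite{Ma,He2}. The operator $\mathcal L_\delta$ has the simple dominant eigenvalue $1$, with an eigenfunction $h$ positive on $[0,1]$. The series $\sum_D\cn D^{-2\omega}$ has a simple pole at $\omega=\delta$ with positive residue. By the Wiener--Ikehara theorem it now suffices to show that $\mathcal L_{\delta+it}F=F$ with $F\ne0$ forces $t=0$ and $F=\mathrm{const}\cdot h$.

Put $\tilde F=F/h$ on $\mathfrak C_\A\times\Gamma_m$. It is not identically zero, by analyticity. The equation expresses $\tilde F(x,g)$ as a convex combination of the numbers $(a+x)^{-2it}\tilde F(1/(a+x),gM_a)$. At a maximum of $|\tilde F|$ all these numbers equal $\tilde F(x,g)$. Every forward orbit of the maps $(x,g)\mapsto(1/(a+x),gM_a)$ is dense. Hence $|\tilde F|$ is constant and these equalities hold everywhere.

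Let $\lambda_D$ be the leading eigenvalue of $M(D)$. Evaluating along the periodic orbit given by $D$ repeated $|\Gamma_m|$ times, we get $t|\Gamma_m|\log\lambda_D\in\pi\Z$. If $t\ne0$, the matrices of even words with $\cn D\le X$ have only $O(\log X)$ different traces. By the divisor bound each trace occurs $O(X^{1+\ep})$ times. This contradicts \eqref{hen}, since $2\delta>1$. Thus $t=0$, and $\tilde F$ is constant along a dense orbit, hence constant.
\end{proof}

\section{The dissection of the circle}\label{diss}
Covering a longer interval by shorter ones, we may assume $L=N^\kappa$. Put
\[
I=[N,N+L],\qquad s=N/L=N^\sigma,\qquad 0<\sigma<1/2.
\]
We shall need the inequality
\begin{equation}\label{cond}
3\sigma+4\gamma(1+\gamma)\kappa<2\delta^2,\quad\text{that is,}\quad\kappa>\frac{3-2\delta^2}{(2\delta-1)(5-2\delta)}.
\end{equation}
For $\delta<5/6$ it is part of the hypothesis. For $\delta\ge5/6$ we have $\gamma\le1/6$, and $\kappa_0(\delta)$ exceeds the last fraction by
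\[
\frac{1-6\gamma+4\gamma^2-10\gamma^3+6\gamma^4}{\delta(1+\delta)(2\delta-1)(5-2\delta)}>0.
\]

Let $w$ be smooth, supported in $[1/2,3]$, and equal to $y^{1-2\delta}$ on $[2/3,2]$. Put
\[
f(n)=\frac{R(n)w(n/N)}{C_\A N^{2\delta-1}},\qquad \Sigma(c)=\sum_nf(n)c(n).
\]
Let $c$ be any function supported on $I$ with $\|c\|_2^2\le L$. We split it according to its spectrum.

Choose powers of two $Q_1\asymp L^{2\gamma}$ and $P\asymp sQ_1$. For $Q=1,2,4,\ldots,Q_1$ let $\mathfrak F_Q$ be the set of reduced fractions $a/q$ modulo $1$ with $Q\le q<2Q$. Let $\chi$ be smooth and even, with $0\le\chi\le1$, equal to $1$ on $[-1/2,1/2]$ and supported in $[-1,1]$. Define $c_\infty$ by
\[
\hat c_\infty(\theta)=\hat c(\theta)\Bigl(1-\sum_Q\sum_{a/q\in\mathfrak F_Q}\chi\bigl((\theta-a/q)NQ/P\bigr)\Bigr).
\]
The arcs are disjoint, because $PQ_1=o(N)$.

Put $\chi_1=\chi$, and $\chi_K(x)=\chi(x/K)-\chi(2x/K)$ for $K=2,4,\ldots$ Then $\chi(xQ/P)=\sum_{K\le P/Q}\chi_K(x)$. Fix a large power of two $Z$ and put $m=Z!$. Define
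\[
\hat c_0(\theta)=\hat c(\theta)\sum_{a\bmod m}\chi\bigl((\theta-a/m)N/Z\bigr),\qquad
\hat c_{Q,K}(\theta)=\hat c(\theta)\sum_{a/q\in\mathfrak F_Q}\chi_K\bigl((\theta-a/q)N\bigr),
\]
where the fractions with $q\mid m$ are omitted from the last sum if $K\le Z$. For large $N$,
\begin{equation}\label{split}
c=c_0+\sum_{\substack{Q\le Q_1\\Z/2<QK\le P}}c_{Q,K}+c_\infty.
\end{equation}

With $S=\min(K,s)$ we have, for every fixed $j$,
\begin{equation}\label{piece}
\|c_{Q,K}\|_2^2\ll\frac{LS}s,\qquad |c_{Q,K}(n)|\ll\frac{Q^2K}s\Bigl(1+\frac{|n-N|S}N\Bigr)^{-j}.
\end{equation}
The first bound is trivial for $K\ge s$. For $K<s$ it follows on integrating the large sieve inequality $\sum_{a/q}|\hat c(a/q+\beta)|^2\ll(L+Q^2)L\ll L^2$ over $|\beta|\le K/N$. The second holds because $c_{Q,K}$ is the convolution of $c$ with a kernel of size $O(Q^2KN^{-1}(1+|n|K/N)^{-j})$. Similarly, since $P/Q\gg s$,
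\begin{equation}\label{pieceinf}
\|c_\infty\|_2^2\le L,\qquad|c_\infty(n)|\ll N^{3}\bigl(1+|n-N|s/N\bigr)^{-j}.
\end{equation}

\part{Estimates of exponential sums}
\section{General estimates}
Let $2\le U\le N/2$ and $V=N/U$. Fix a nonnegative Schwartz function $\Phi$ on $\R^2$ that is at least $1$ on a sufficiently large square about the origin and has Fourier transform supported in $[-1,1]^2$. For $\psi\in\ell^1(\Z)$ and $D,D'\in\V$, with $v=v(D)$ and $v'=v(D')$, put
\[
\C(D,D')=\sum_{u\in\Z^2}\Phi(u/U)\psi(vu)\overline{\psi(v'u)}.
\]
Poisson summation gives
\begin{equation}\label{poisson}
|\C(D,D')|\ll U^2\iint_{\|\theta v-\theta'v'\|\le1/U}|\hat\psi(\theta)\hat\psi(\theta')|\,d\theta\,d\theta'.
\end{equation}

\begin{Le}\label{CS}
If $1\le G=o(V)$, then
\[
|\Sigma(\psi)|^2\ll N^{2-4\delta}(UG)^{2\delta}\sum|\C(D,D')|,
\]
where the sum is over the pairs in $\V$ having a common suffix with continuant at least $G$.
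\end{Le}
\begin{proof}
Each word counted by $f$ is uniquely $(D,F)$ with $F\in\mathcal S(U)$, and then $D\in\V$. The weight $w(vu/N)$ is a smooth function of the bounded variables $v/V$ and $u/U$. Expanding it in a Fourier series in $v$, we may write it as $\sum_{l\in\Z^2}\alpha_l(v)\beta_l(u)$ with $|\alpha_l|=1$ and $\beta_l\ll(1+|l|)^{-3}$. Let $\V_H$ consist of the words in $\V$ with suffix $H$. Then, for some $l$,
\[
|\Sigma(\psi)|\ll N^{1-2\delta}\sum_{H\in\mathcal S(G)}\sum_{F\in\mathcal S(U)}\Bigl|\sum_{D\in\V_H}\alpha_l(v(D))\psi(v(D)u(F))\Bigr|.
\]
Apply the Cauchy--Schwarz inequality in $(H,F)$ and use \eqref{hen}. Then extend $u(F)$ to $\Z^2$ with the weight $\Phi(u/U)$ and expand the square.
\end{proof}

We record the normalization once. Suppose that $\|\psi\|_2^2\ll LS/s$, and that a set of pairs contributes $O(U^2N^{-1}\|\psi\|_2^2\,\mathcal N)$ to $\sum|\C(D,D')|$. Then its contribution to the bound for $|\Sigma(\psi)|^2/L^2$ is
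\begin{equation}\label{norm}
\ll SG^{2\delta}U^{2\gamma}V^{-4\delta}\mathcal N.
\end{equation}

\begin{Le}\label{far}
Let $S,X\ge1$, and suppose that $|\psi(n)|\ll W(1+|n-N|S/N)^{-j}$ for every fixed $j$. If $|x(D)-x(D')|\ll1/S$, then either the pair is $\max(1,S/X)$-close or $\C(D,D')\ll W^2U^2X^{-j}$ for every fixed $j$.
\end{Le}
\begin{proof}
We may assume $X\le S/2$. Suppose that some $u$ with $|u|\le XU$ has both $vu$ and $v'u$ within $XN/S$ of $N$. Since $v'=\frac{\cn{D'}}{\cn D}v+O(V/S)$, it follows that $\cn{D'}/\cn D=1+O(X/S)$. If there is no such $u$, the decay of $\Phi$ and $\psi$ gives the second alternative.
\end{proof}

\section{The pieces $c_{Q,K}$}\label{arcs}
\begin{Le}\label{arcle}
For $Q\le Q_1$ and $QK\le P$ one has $\Sigma(c_{Q,K})\ll L(QK)^{-\ep_1/4}$, uniformly in $Z$.
\end{Le}
\begin{proof}
Put $S=\min(K,s)$ and $X=(QK)^\ep$. With a large constant $C_1$, apply Lemma \ref{CS} with $G=1$ and
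\[
U=\min(U_1,U_2),\qquad U_1=C_1Q^2K\min(1,S/Q^\delta)^{1/2},\qquad U_2=(N^{2\delta-\ep_1}/S)^{1/2}.
\]
Then $V^2\ge N^{2\gamma}S\gg QK$. By \eqref{piece} and Lemma \ref{far}, the pairs with $|x(D)-x(D')|\ll1/S$ that are not $\max(1,S/X)$-close contribute
\[
\ll L^2U^{2\gamma}Q^4K^2X^{-j}\ll L^2(QK)^{-1}
\]
for $j$ large enough. We discard them.

For the other pairs use \eqref{poisson} and $2|\hat\psi(\theta)\hat\psi(\theta')|\le|\hat\psi(\theta)|^2+|\hat\psi(\theta')|^2$. By symmetry we may fix $\theta=a/q+\beta$ in the spectrum and estimate the total measure of the corresponding $\theta'=a'/q'+\beta'$. Here $\beta,\beta'\ll K/N$, and $|\beta|,|\beta'|\asymp K/N$ if $K>1$. If $\theta v-\theta'v'=\mathbf k+O(1/U)$ with $\mathbf k\in\Z^2$, then the integer vector $\mathbf r=aq'v-a'qv'-qq'\mathbf k$ satisfies
\begin{equation}\label{r}
\frac{\mathbf r}{qq'}=\beta'v'-\beta v+O(1/U),\qquad|\mathbf r|\ll\varrho:=\frac{Q^2K}U.
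\end{equation}
Given $D,D',a'/q',\mathbf r$, this confines $\beta'$ to an interval of length $O(1/N)$. So in \eqref{norm} we may take for $\mathcal N$ the maximum over $\theta$ of the number of these quadruples.

\emph{The case $\mathbf r=0$.} We have $av/q\equiv a'v'/q'$ modulo $\Z^2$. As $v$ and $v'$ are primitive, it follows that $q=q'$, that $q\mid\det(v,v')$, and that $a'$ is determined by the pair. By \eqref{r}, $|x(D)-x(D')|\ll1/K$. So the pair is $S'$-close with $S'=\max(1,S/X)$, and it is degenerate or of type $T\gg K$. Apply Lemma \ref{pairs}(c) with $S'$ in place of $S$ and $Y=S'^\delta$, and sum over $T$. The number of pairs is
\[
\ll X\bigl(V^{4\delta}S^{\gamma^2-1}(KQ)^{-\delta}+V^{2\delta}\log N\bigr).
\]
Since $U^2\ll Q^{4-\delta}K^2S$ and $U\le U_2$, the quantity \eqref{norm} is
\begin{equation}\label{rzero}
\ll X\bigl(U^{2\gamma}S^{\gamma^2}(KQ)^{-\delta}+SU^2N^{-2\delta}\log N\bigr)\ll X\bigl((QK)^{\gamma^2+4\gamma-1}+N^{-\ep_1}\log N\bigr).
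\end{equation}

\emph{The case $\mathbf r\ne0$.} Here $\mathbf r\equiv aq'v\pmod q$, so $q\mid\det(\mathbf r,v)$. Let $g$ be the greatest common divisor of the coordinates of $\mathbf r$. Lemma \ref{window} with modulus $q/(q,g)$ leaves $O((gV^2/Q)^\delta)$ words $D$. Summing over $\mathbf r$ gives $O(\varrho^2(V^2/Q)^\delta)$ choices of $(\mathbf r,D)$.

Each choice determines $q'$ modulo $q$, so there are $O(1)$ values of $q'$. Next,
\[
a'v'\equiv(aq'v-\mathbf r)/q\pmod{q'}.
\]
This fixes the image of $v'$ in $\mathbb P^1(\Z/q'\Z)$, and it fixes $a'$ once $v'$ is known. By \eqref{r}, $x(D')$ lies in a given interval of length $O(1/K)$. Lemma \ref{window} leaves $O((V^2/(KQ))^\delta)$ words $D'$. Hence \eqref{norm} is
\begin{equation}\label{rnon}
\ll SU^{2\gamma}\varrho^2K^{-\delta}Q^{-2\delta}.
\end{equation}

If $U=U_1$ and $Q^\delta\le S$, then $|\mathbf r|<1$ by the choice of $C_1$, so this case does not occur. If $U=U_1$ and $Q^\delta>S$, then $\varrho^2\ll Q^\delta/S$, and \eqref{rnon} is covered by \eqref{rzero}. If $U=U_2$, then \eqref{rnon} is
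\[
\ll S^{1+\delta}(Q^2K)^{2-\delta}N^{-2\delta^2+\ep_1}\ll s^3Q_1^{4-2\delta}N^{-2\delta^2+\ep_1}\ll N^{-\ep_1}
\]
by \eqref{cond}. As $QK\le N$, all the contributions are $O((QK)^{-\ep_1/2})$.
\end{proof}

\section{A large sieve inequality with uneven weights}
Let $M\le N$ be a positive integer, let $C\ge1$ be a constant, and put
\[
b(y)=\Bigl(\int_{\|\theta-y\|\le C/M}|\hat\psi(\theta)|^2d\theta\Bigr)^{1/2}.
\]

\begin{Le}\label{sieve}
Let $1\le Q\le M$. For $Q\le d<2Q$ and $\lambda\in(\Z/d\Z)^*$ let $\Pi(d,\lambda)\ge0$, and suppose that
\[
\sum_{d,\lambda}\Pi(d,\lambda)\le\Pi_1,\qquad\Pi(d):=\sum_\lambda\Pi(d,\lambda)\le\Pi_2,\qquad\Pi(d,\lambda)\le\Pi_3.
\]
Then
\[
\sum_{d,\lambda}\Pi(d,\lambda)\sideset{}{^*}\sum_{x\bmod d}b\Bigl(\frac xd\Bigr)b\Bigl(\frac{\lambda x}d\Bigr)\lessapprox\|\psi\|_2^2\min\Bigl\{\Pi_2\Bigl(1+\frac{Q^2}M\Bigr),\ \Pi_1\frac QM+\Pi_3Q\Bigr\}.
\]
\end{Le}
\begin{proof}
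The first bound follows from the Cauchy--Schwarz inequality, since each $\theta$ is within $C/M$ of $O(1+Q^2/M)$ of the fractions $x/d$.

For the second, fix $d$ and suppose that $b(x/d)\le b'(x)+b''(x)$ with $b',b''\ge0$ on $(\Z/d\Z)^*$. We have $\sum_\lambda\Pi(d,\lambda)^2\le\Pi(d)\Pi_3$. Young's inequality on this group therefore gives
\begin{equation}\label{young}
\sum_\lambda\Pi(d,\lambda)\sideset{}{^*}\sum_xb(x/d)b(\lambda x/d)\le\bigl(\Pi(d)^{1/2}\|b'\|_2+\Pi_3^{1/2}\|b''\|_1\bigr)^2.
\end{equation}
We construct a suitable decomposition for each $d$.

Let $b_j^2$ be the integral of $|\hat\psi|^2$ over $[j/M,(j+1)/M]$, $j\bmod M$. Then $b(y)$ is at most the sum of the $b_j$ with $\|y-j/M\|\le(C+1)/M$. Divide the $j$ with $b_j>\|\psi\|_2/M$ into $O(\log N)$ sets $J$, on each of which $b_j\asymp\beta_J$. Thus $\sum_J\beta_J^2|J|\ll\|\psi\|_2^2$. Put
\[
n_J(d)=\#\{j\in J:\|dj/M\|\le2(C+1)Q/M\}.
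\]
The part of the majorant of $x\mapsto b(x/d)$ that comes from $J$ has $\ell^1$ norm $O(\beta_Jn_J(d))$ and squared $\ell^2$ norm $O(\beta_J^2n_J(d))$.

Majorize the condition in $n_J(d)$ by a Fej\'er polynomial of degree $O(M/Q)$ with coefficients $F_l\ll Q/M$. This gives
\[
n_J(d)\ll|J|Q/M+e_J(d),\qquad e_J(d)=\Bigl|\sum_{l\ne0}F_l\sum_{j\in J}e(jld/M)\Bigr|.
\]
By the Cauchy--Schwarz inequality, the divisor bound for $n=ld$, and Parseval's identity,
\[
\sum_de_J(d)^2\lessapprox\frac QM\sum_{|n|\ll M}\Bigl|\sum_{j\in J}e(jn/M)\Bigr|^2\ll Q|J|.
\]

Put into $b''$ the sets $J$ with $e_J(d)>|J|Q/M$. Put into $b'$ the other sets $J$ and the indices with $b_j\le\|\psi\|_2/M$. Then
\[
\|b'\|_2^2\lessapprox\frac QM\|\psi\|_2^2,\qquad\sum_d\|b''\|_1^2\lessapprox\sum_J\beta_J^2\sum_de_J(d)^2\lessapprox Q\|\psi\|_2^2.
\]
Summing \eqref{young} over $d$ proves the lemma.
\end{proof}

\section{The piece $c_\infty$}\label{rest}
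\begin{Le}\label{restle}
One has $\Sigma(c_\infty)=o(L)$.
\end{Le}
\begin{proof}
Apply Lemma \ref{CS} with
\[
G=s^{1/2},\qquad V^2=s^{1+\delta}N^{2\gamma+\ep_1},\qquad U=N/V.
\]
The hypothesis $\kappa>\kappa_0(\delta)$ shows that for some $\eta>0$, independent of the sufficiently small $\ep_1$,
\begin{equation}\label{Vsize}
V^2\le N^{2\delta-1-\eta}\quad(\delta<5/6),\qquad V^{2\delta}\le N^{2\delta-1-\eta}\quad(\delta\ge5/6).
\end{equation}
In particular $V=o(U)$. Also $s\le V^\delta$, because $\sigma<1/2<2\delta/(2+\delta)$. The factor in \eqref{norm} is $\Lambda=s^{1+\delta}U^{2\gamma}V^{-4\delta}$, and direct computation gives
\begin{equation}\label{two}
\Lambda V^{2\delta}=N^{-\ep_1},\qquad\Lambda V^{4\delta}s^{\gamma^2-1}(sQ_1)^{-\delta}=U^{2\gamma}s^{\gamma^2}Q_1^{-\delta}\asymp N^{-\gamma\ep_1}.
\end{equation}
All pairs in Lemma \ref{CS} have $|x(D)-x(D')|\ll1/s$. By \eqref{pieceinf} and Lemma \ref{far} we may keep only the $sN^{-\ep}$-close ones.

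\emph{Step 1: the correlation of one pair.} Suppose that $tv'$ is within $2/U$ of $\mathbf k\in\Z^2$. Then $\det(\mathbf k,v')\ll V/U$, so this determinant vanishes and $\|t\|\ll1/N$. Thus, in \eqref{poisson}, each of $\theta,\theta'$ confines the other to a set of measure $O(1/N)$. By Schur's test $\C(D,D')\ll U^2N^{-1}\|c_\infty\|_2^2$. The degenerate pairs therefore contribute $O(\Lambda V^{2\delta})$, which is acceptable by \eqref{two}.

Now take a pair of type $T\gg s$. Let $\Delta=|\det(v,v')|\asymp V^2/T$, and let $\lambda$ be the unit with $v'\equiv\lambda v\pmod\Delta$. Suppose that $\theta v-\theta'v'=\mathbf k+O(1/U)$. Write $\mathbf k=(yv-y'v')/\Delta$ with integers $y,y'$. Then $y\equiv\lambda y'\pmod\Delta$, and by Cramer's rule
\[
|\theta-y/\Delta|+|\theta'-y'/\Delta|\ll\frac V{U\Delta}\ll\frac TN.
\]
Define $b$ as in Lemma \ref{sieve}, with $\psi=c_\infty$ and $M\asymp N/T$. Apply Schur's test for each $y'$ modulo $\Delta$ and reduce the fraction $y'/\Delta$. We obtain
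\[
\C(D,D')\ll\frac{U^2}N\sum_{d\mid\Delta}\ \sideset{}{^*}\sum_{x\bmod d}b(x/d)b(\lambda x/d).
\]

\emph{Step 2: the weights.} There are $O(\log^2N)$ choices of $T$ and of a dyadic range $Q\le d<2Q$. Fix one. We may assume
\begin{equation}\label{range}
sQ_1\ll TQ\ll V^2.
\end{equation}
The upper bound holds since $d\mid\Delta$, and it implies $Q\le M$. The lower bound is clear for $Q>Q_1$. For $Q\le Q_1$ it holds unless all $b(x/d)$ vanish, because $\hat c_\infty=0$ within $P/(2NQ)$ of $\mathfrak F_Q$.

Let $\Pi(d,\lambda)$ be the number of retained pairs of type $T$ with $v'\equiv\lambda v\pmod d$. We use Lemma \ref{pairs} with $S=sN^{-\ep}$. Part (c) with $Y=S$ and modulus $1$, together with the divisor bound and $s\le V^\delta$, gives
\[
\Pi_1\lessapprox V^{4\delta}s^{-1}T^{-\delta}+s^\gamma V^{2\delta}\ll V^{4\delta}s^{-1-\delta}.
\]
Part (a), part (c) with $Y=S^\delta$, and part (b) give
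\[
\Pi_2\lessapprox\min\bigl\{V^{4\delta}(TsQ)^{-\delta},\ V^{4\delta}s^{\gamma^2-1}(TQ)^{-\delta}+V^{2\delta}\bigr\},\qquad
\Pi_3\lessapprox(T/s)^\delta V^4(TQ)^{-2}.
\]

\emph{Step 3: the case $Q^2T\le N$.} By the first bound of Lemma \ref{sieve} the contribution is $\lessapprox\Lambda\Pi_2$. This is $\lessapprox N^{-\gamma\ep_1}$ by \eqref{two} and \eqref{range}.

\emph{Step 4: the case $Q^2T>N$.} Lemma \ref{sieve} bounds the contribution by $\min(\Delta_1,\Delta_0+\Delta_2)$, up to a factor $N^{O(\ep)}$, where
\[
\Delta_1=\frac{U^{2\gamma}sT^\gamma Q^{1+\gamma}}N,\qquad
\Delta_0=\frac{U^{2\gamma}V^2}N=N^{1-2\delta}V^{2\delta},\qquad
\Delta_2=\frac{U^{2\gamma}sV^{4\gamma}}{T^{1+\gamma}Q}.
\]
If $\delta<5/6$, then $Q\ll V^2/T$ and $T\gg s$ give $\Delta_1\ll N^{1-2\delta}V^2\le N^{-\eta}$.

If $\delta\ge5/6$, then $\Delta_0\le N^{-\eta}$ by \eqref{Vsize}. Moreover, since $T\gg s$,
\[
\min(\Delta_1,\Delta_2)^{2+\gamma}\le\Delta_1\Delta_2^{1+\gamma}\ll N^{4\gamma+2\gamma^2-1}V^{2\gamma^2}s^{1-\gamma^2}.
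\]
Here $V^2\le N^{(2\delta-1)/\delta}$ and $\sigma<(2\delta^2-1)/(\delta+\delta^2)$. So the exponent of $N$ on the right is at most
\[
-\frac{(1-\gamma)(1-6\gamma)+\gamma^3(3-2\gamma)}{\delta(1+\delta)},
\]
which is negative for $0<\gamma\le1/6$.

Taking $\ep$ small enough, we conclude that $|\Sigma(c_\infty)|^2/L^2$ is bounded by a negative power of $N$.
\end{proof}

\section{The proof of Theorems \ref{main} and \ref{var}}
Take $Z\ge k^2$, so that $k^2\mid m$. Let $\check\chi$ be the inverse Fourier transform of $\chi$; its integral is $1$. By the definition of $c_0$,
\[
\Sigma(c_0)=\sum_{n_0\in I}c(n_0)\,\frac{mZ}N\sum_{n\equiv n_0\ (\mathrm{mod}\ m)}f(n)\,\check\chi\Bigl(\frac{(n-n_0)Z}N\Bigr).
\]
Let $N\to\infty$ with $Z$ fixed. By Lemma \ref{renewal} and partial summation, the coefficient of $c(n_0)$ is, uniformly for $n_0\in I$,
\[
\Sg_m(n_0)\int y^{2\delta-1}w(y)\,Z\check\chi\bigl(Z(y-1)\bigr)\,dy+o(1)=\Sg_m(n_0)+O(1/Z)+o(1).
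\]
By Lemma \ref{sing}, both $\Sg$ and $\Sg_m$ are $O(1)$, and
\[
\sum_{n\in I}|\Sg(n)-\Sg_m(n)|^2\ll\sum_{n\in I}\Bigl(\frac1Z+\sum_{p\mid n,\ p>Z}\frac1p\Bigr)\ll\frac LZ+\log N.
\]
Combining these estimates with \eqref{split} and Lemmas \ref{arcle} and \ref{restle}, we get
\[
\sum_{n\in I}\bigl(f(n)-\Sg(n)\bigr)c(n)\ll LZ^{-\ep_1/8}+o(L),
\]
uniformly over all $c$ supported on $I$ with $\|c\|_2^2\le L$. The implied constant does not depend on $Z$. Take $c$ proportional to $f-\Sg$ on $I$, let $N\to\infty$, and then let $Z\to\infty$. Since $f(n)=R(n)/(C_\A n^{2\delta-1})$ on $I$, this proves Theorem \ref{var}.

Let $\mathfrak E$ be the set of admissible $n\in I$ outside $\D_\A$. On it $R(n)=0$, so $\sum_{n\in\mathfrak E}\Sg(n)^2=o(L)$. By Lemma \ref{sing},
\[
\sum_{n\in\mathfrak E}\frac1{\Sg(n)}\ll\sum_{n\in I}\frac n{\varphi(n)}\le\sum_{d\le2N}\frac{L/d+1}{\varphi(d)}\ll L.
\]
H\"older's inequality now gives
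\[
\#\mathfrak E\le\Bigl(\sum_{n\in\mathfrak E}\Sg(n)^2\Bigr)^{1/3}\Bigl(\sum_{n\in\mathfrak E}\frac1{\Sg(n)}\Bigr)^{2/3}=o(L).
\]
The admissible integers include a full residue class modulo $k^2$, so $I$ contains $\gg L$ of them. Theorem \ref{main} is proved.

\end{document}
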